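# Sharp regularity thresholds for the control of stochastic heat equations by localized forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how regular in space the coefficients of a stochastic heat equation must be for one localized adapted force to control it. Suppose that their Fourier coefficients are $O(e^{-\omega(|k|)})$. Approximate controllability holds throughout this class if and only if $\int^\infty\omega(\xi)\xi^{-2}d\xi=\infty$. In particular, a backward stochastic heat equation with a small smooth coefficient can have a nonzero compactly supported solution. Null controllability holds throughout the class if the largest distance to the control region is less than
$$\frac4\pi\liminf_{M\to\infty}\int_M^{M^2}\frac{\omega(\xi)}{\xi^2}\,d\xi ,$$
and fails for some coefficient if it is greater.

## 1. Introduction

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ and let $G_0\subset\mathbb T^d$ be nonempty and open. Let $(W_j)$ be finitely or countably many independent Brownian motions, with their augmented natural filtration. Consider
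$$dy=(\Delta y+ay+B\cdot\nabla y+\mathbf 1_{G_0}u)\,dt+\sum_j(b_jy+\mathbf 1_{G_0}v_j)\,dW_j,\qquad y(0)=y_0\in L^2(\mathbb T^d).\tag{1}$$
The coefficients $a$, $B$, $b=(b_j)$ are bounded and progressively measurable, with values in $\mathbb R$, $\mathbb R^d$, $\ell^2$. The controls are progressively measurable, with $\mathbb E\int_0^T(\|u\|^2+\|v\|^2)dt<\infty$.

The adjoint equation is
$$dz=-\big(\Delta z+az-\nabla\cdot(Bz)+b\cdot Z\big)dt+\sum_jZ_j\,dW_j .\tag{2}$$
We use the standard variational well-posedness of both equations (see [12]). Itô's formula gives
$$\mathbb E\langle y(T),z(T)\rangle-\langle y_0,z(0)\rangle=\mathbb E\int_0^T\!\!\int_{G_0}(uz+v\cdot Z)\,dx\,dt.\tag{3}$$

The system is *null controllable* at time $T$ if every $y_0$ can be steered to $y(T)=0$ almost surely. It is *approximately controllable* if the states reachable from every $y_0$ are dense in $L^2(\Omega,\mathcal F_T;L^2)$. Our positive results use $v=0$. Our negative results allow any $v$.

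### Previous results

If $v$ acts on the whole domain, null controllability was proved by Tang and Zhang [16]. Baroun, Boulite, Elgrou and Maniar [2] extended this to bounded convection terms.

The problem with $v=0$ goes back to [1, 15]. Lü [10] treated coefficients independent of $x$. Lü and Zhang [13, §12.2] conjectured null controllability for all bounded adapted coefficients. The best results known to me are the following.

* **Analytic coefficients.** Lü and Wang [11] proved null and approximate controllability on $\mathbb T^d$ when $b$ is analytic in $x$. Liu and Wu [9] added drift terms and measurable space-time control sets. Hernández-Santamaría and Peralta [4] treated classes of cylindrical noises, including analytic multipliers.
* **Gevrey coefficients.** Huang and Liu [5] disproved the conjecture, with a deterministic time-independent $b$ in any Gevrey class of order greater than one. Their $b$ vanishes near $G_0$, so it belongs to no quasi-analytic class. Their argument disproves an observability inequality and does not decide approximate controllability.

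Two questions remain. Does approximate controllability, equivalently unique continuation for (2), hold for all bounded or all smooth coefficients? Where between the analytic and Gevrey classes does null controllability break down?

### New results

A *weight* is a continuous, strictly increasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$, such that $\omega(\xi)/\xi$ is nonincreasing and tends to $0$, and $\omega(\xi)/\log\xi\to\infty$. Weights are subadditive.

A coefficient $c$ is *of class $\omega$* if $|\hat c(t,k)|\le Ce^{-\omega(|k|)}$ for all $t$ and all $k\in\mathbb Z^d$, with a deterministic constant $C$. Put
$$\mathcal I(M,N)=\frac4\pi\int_M^N\frac{\omega(\xi)}{\xi^2}d\xi,\qquad \rho_\omega=\liminf_{M\to\infty}\mathcal I(M,M^2),\qquad \rho(G_0)=\max_{x\in\mathbb T^d}\operatorname{dist}(x,G_0).$$
The weight is *quasi-analytic* if $\mathcal I(1,\infty)=\infty$.

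**Theorem 1 (approximate controllability).**

(a) *Let $\omega$ be quasi-analytic and let $a,B,b$ be of class $\omega$. Then (1) with $v=0$ is approximately controllable for every $G_0$ and every $T>0$.*

(b) *Suppose $\omega$ is not quasi-analytic. Let $\mathcal O$ be an open ball and $\varepsilon>0$. Take one Brownian motion, $a=0$ and $B=0$. There are an adapted $b$ with $|\hat b(t,k)|\le\varepsilon e^{-\omega(|k|)}$ and a solution $(z,Z)$ of (2) on $[0,\infty)$ with $z(0)\ne0$, such that $b,z,Z$ are supported in a fixed compact subset of $\mathcal O$. If $G_0\cap\mathcal O=\emptyset$, then for every $T>0$ and all controls $u,v$,*
$$\mathbb E\|y(T)\|^2\ge c_T\langle y_0,z(0)\rangle^2,\qquad c_T>0 .$$

Since the supports are compact, (b) also holds for the Dirichlet problem in any bounded domain containing $\mathcal O$.

**Theorem 2 (null controllability).**

(a) *Let $\rho(G_0)<\rho_\omega$ and let $a,B,b$ be of class $\omega$. Then (1) with $v=0$ is null controllable at every $T>0$.*

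(b) *Let $\rho(G_0)>\rho_\omega$ and $\varepsilon>0$. Take one Brownian motion, $a=0$ and $B=0$. There is a deterministic continuous $b(t,x)$ with $|\hat b(t,k)|\le\varepsilon e^{-\omega(|k|)}$ such that no controls $u,v$ steer $y_0=1$ to zero at any time.*

The same thresholds govern a natural autonomous equation. Let $e_k(x)=\cos(k\cdot x)+\sin(k\cdot x)$ and take
$$a=0,\qquad B=0,\qquad b_k=q_ke_k\quad(k\in\mathbb Z^d),\qquad q_k=q_{-k},\qquad q\in\ell^2.\tag{4}$$
This is spatially homogeneous Gaussian noise with spectrum $q_k^2$.

**Theorem 3 (homogeneous noise).** *Assume (4) with $q_k\ge ce^{-\omega(|k|)}$ for some $c>0$, and let $T>0$. If $\rho(G_0)>\rho_\omega$, then (1) is not null controllable. If $\rho(G_0)>0$ and $\omega$ is not quasi-analytic, then (1) is not approximately controllable.*

For $q_k=e^{-\omega(|k|)}$ and $\overline{G_0}\neq\mathbb T^d$, the three theorems give the following.

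| $\omega(\xi)$ for large $\xi$ | Approximately controllable | Null controllable |
|---|---|---|
| $\xi/\log^s\xi$, $0<s<1$ | yes | yes |
| $\kappa\,\xi/\log\xi$ | yes | yes if $\rho(G_0)<\frac{4\log2}{\pi}\kappa$, no if $\rho(G_0)>\frac{4\log2}{\pi}\kappa$ |
| $\xi/(\log\xi\,\log\log\xi)$ | yes | no |
| $\xi/\log^s\xi$ or $\xi^{1/s}$, $s>1$ | no | no |

The classes in the first row strictly contain the analytic functions. We do not decide the equality case $\rho(G_0)=\rho_\omega$. Our positive results are for the torus and for open control sets.

### Method

The key idea of [2], which comes from Imanuvilov–Yamamoto [6] and X. Liu [8], is a duality technique. One solves an auxiliary control problem with Fursikov–Imanuvilov weights [3] and pairs its solution with the stochastic equation by Itô's formula. The regularity of the auxiliary solution lets a troublesome term be measured in a negative norm, which in [2] is $H^{-1}$.

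Our proofs of the obstructions resemble this technique. Our auxiliary control has the form $r\Phi_0$, where $\Phi_0$ is a doubly exponential weight and $r$ is of class $\omega$. The pairing then sees $y\Phi_0$ only in the norm dual to that class, and the Itô correction dominates this norm.

Theorem 1(a) is a short extension of the energy estimate of [11]. The matching constant in Theorem 2(a) comes from a maximum principle for $\log\mathbb E|z|^2$ in the complex domain. We finish with Miller's telescoping argument [14].

Since $e^{-\tau}\omega(e^\tau)$ is nonincreasing in $\tau$, for $M>1$ and $0<\eta<1$ we have
$$\mathcal I(M,M^{2+\eta})\le(1+\eta)\,\mathcal I(M,M^2),\qquad \mathcal I(M,M^{2-\eta})\ge(1-\eta)\,\mathcal I(M,M^2).\tag{5}$$
We write $H_\omega$ for the Hilbert space with norm $\|f\|_\omega^2=\sum_ke^{2\omega(|k|)}|\hat f(k)|^2$. Functions on $\mathbb T^d$ are identified with periodic functions on $\mathbb R^d$. The dot product on $\mathbb C^d$ is bilinear.

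## 2. The auxiliary control problem

**Proposition 4.** *Let $\omega$ be a weight, let $0<\eta\le1/100$, and let $M$ be sufficiently large. Put*
$$\gamma=M^2\log^6M,\qquad R(M,N)=2\eta+(1+6\eta)\,\mathcal I(M,N)\quad(M\le N\le\infty).$$
*There are a function $\Phi_0\ge0$ on $\mathbb R^d$ and functions $\Phi^\theta,r^\theta$ on $[0,\infty)\times\mathbb R^d$, for $\theta\in[0,1]^d$, with the following properties. They are continuous in $\theta$, real for $\theta=0$, and smooth in $(s,x)$ with all derivatives rapidly decreasing, uniformly in $\theta$. Moreover:*

1. $(\partial_s+\Delta+\gamma)\Phi^\theta=r^\theta\Phi_0$ *and* $\Phi^\theta(0,x)=e^{i\theta\cdot x}\Phi_0(x)$.
2. *The Fourier transform in $x$ satisfies*
$$|\hat r^\theta(s,\xi)|+|\partial_s\hat r^\theta(s,\xi)|\le M^{-1}e^{-s}(1+|\xi|)^{-d}e^{-\omega(|\xi|)}.$$
3. $\Phi_0\ge e^{-M}$ *for* $|x|\le\eta/2$, *and* $|\Phi^\theta|+|\partial_s\Phi^\theta|\le e^{-s-|x|-N/4}$ *for* $|x|\ge R(M,N)$.
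4. *If $\omega$ is not quasi-analytic, all these functions vanish for* $|x|\ge R(M,\infty)$.

*Proof.* We first take $\delta>0$ small in terms of $\eta$ and $d$, and then take $M$ large. Constants in $O(\delta)$ depend only on $d$. The constants $c,C>0$ may depend on $\omega,\eta,\delta,d$, but not on $M,x,s,\theta$.

**Step 1: the function $\Phi_0$.** Put $\tau_0=\log M$, $\bar\tau=\max(\tau,\tau_0)$ and $\alpha=\pi/4-3\eta$. The function
$$\ell_0(\tau)=e^{-\bar\tau}\omega(e^{\bar\tau})+\bar\tau^{-2}$$
is nonincreasing on $\mathbb R$. Its maximum $\ell_0(\tau_0)$ tends to $0$ as $M\to\infty$.

Let $\varrho$ be a translate of the probability density $\frac\delta\pi\operatorname{sech}(\delta\tau)$ with $\int_0^\infty\varrho\ge1-\eta$, and set
$$\ell=\frac{\varrho*\ell_0}{\alpha(1-\eta)}.$$
The addition formula for $\cosh$ gives $\varrho(\tau+\lambda)=\varrho(\tau)(1+O(\delta))$ for real $\tau$ and complex $|\lambda|\le3$. Hence $\ell$ is holomorphic near the strip $|\operatorname{Im}\tau|\le3$, and for such $\tau,\lambda$,
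$$\ell_0(\tau)\le\alpha\ell(\tau),\qquad \ell(\tau)\le2\ell_0(\tau_0),\qquad \ell(\tau+\lambda)=\ell(\tau)(1+O(\delta)).\tag{6}$$

Let $X(\tau)=\eta+\int_{\tau_0}^\tau\ell$. This is an increasing bijection from $\mathbb R$ onto $(-\infty,X(\infty))$. We have $\frac1{\alpha(1-\eta)}\le\frac4\pi(1+6\eta)$. For real $\lambda$ we also have
$$\int_{\tau_0}^{\log N}\ell_0(\tau-\lambda)\,d\tau\le\int_M^N\frac{\omega(\xi)}{\xi^2}d\xi+\frac1{\tau_0}+|\lambda|\,\ell_0(\tau_0).$$
Therefore $X(\log N)\le R(M,N)$ for all $N\in[M,\infty]$, once $M$ is large.

Define
$$\psi(x)=(x\cdot x+\delta^2\eta^2)^{1/2},\qquad D=\{\psi<X(\infty)\},\qquad \tau(x)=X^{-1}(\psi(x)),\qquad \phi=e^{\tau(x)}.$$
The set $D$ is a ball or $\mathbb R^d$, and $\phi\to\infty$ at $\partial D$. Put $\Phi_0=e^{-\phi}$ in $D$ and $\Phi_0=0$ outside.

For $x\in D$ write $\ell_x=\ell(\tau(x))$, $\nu_x=\nabla\psi(x)$ and $\bar\phi=\max(\phi(x),M)$. Since $\bar\tau^{-2}\le\ell\le1$,
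$$\phi\le M\iff\psi\le\eta,\qquad \phi\ge N\ \text{ if }|x|\ge R(M,N),\qquad \bar\phi\ge Me^{|x|-\eta},\qquad \ell_x^{-1}\le\log^2\bar\phi .\tag{7}$$
Also $|\nu_x|\le1$ everywhere, and $|\nu_x|^2\ge1-\delta^2$ where $\psi\ge\eta$.

The function $X^{-1}$ solves $g'=1/\ell(g)$. By (6) and the existence theorem for holomorphic differential equations, it extends to the disc of radius $2\ell_x$ about $\psi(x)$, with values within distance $3$ of $\tau(x)$. The function $\psi$ is holomorphic with bounded second derivatives in a fixed tube about $\mathbb R^d$, and $\sup_x\ell_x\to0$ as $M\to\infty$. So $\tau$ extends holomorphically to the complex ball $|\zeta-x|<\ell_x$, and there
$$\nabla\psi(\zeta)=\nu_x+O(\delta),\qquad \ell(\tau(\zeta))=\ell_x(1+O(\delta)),\qquad \ell_x\nabla\tau(\zeta)=\nu_x+O(\delta).\tag{8}$$
The extensions agree on overlaps, because the balls have real centres.

**Step 2: an approximate backward heat flow.** Let
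$$f(\zeta)=e^{i\theta\cdot\zeta-\phi(\zeta)},\qquad H_s(h)=(4\pi s)^{-d/2}e^{h\cdot h/4s},$$
so that $(\partial_s+\Delta)H_s=0$. Fix an even $\chi\in C_c^\infty(\mathbb R^d)$ equal to $1$ for $|w|\le1+\eta$ and to $0$ for $|w|\ge1+2\eta$. Let $\Sigma$ be the closed shell between these radii. For parameters $\nu\in\mathbb C^d$ and $L\in\mathbb C$, put
$$F(s,\zeta;\nu,L)=L^d\int\chi(w)f(\zeta+h)H_s(h)\,dw,\qquad h=L(\nu+iw),$$
and define
$$\Psi(s,\zeta)=F\big(s,\zeta;\nabla\psi(\zeta),\,\delta\ell(\tau(\zeta))\big).$$
For $|\zeta-x|<0.8\,\ell_x$, (8) gives
$$h=\delta\ell_x\big(\nu_x+iw+O(\delta)\big),\qquad |h|\le3\delta\ell_x,\qquad \operatorname{Re}(h\cdot h)\le-\eta\delta^2\ell_x^2\ \text{ for }w\in\Sigma.\tag{9}$$
In particular $\Psi$ is well defined and holomorphic in $\zeta$ there.

The product $fH_s=f(\zeta+h)H_s(h)$ is holomorphic in $h$, and $\nabla_w=iL\nabla_h$. Integration by parts in $w$ gives
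$$\partial_{\nu_j}F=iL^d\int\partial_j\chi\;fH_s\,dw,\qquad \partial_LF=-L^{d-1}\int(w-i\nu)\cdot\nabla\chi\;fH_s\,dw,$$
$$(\partial_s+\Delta_\zeta)F=iL^{d-1}\int\nabla\chi\cdot(H_s\nabla f-f\nabla H_s)\,dw .$$
By the chain rule, $(\partial_s+\Delta)\Psi$ equals $(\partial_s+\Delta_\zeta)F$ plus terms in which $F$ is differentiated at least once in $\nu$ or $L$. Thus every term is an integral over $\Sigma$.

Each differentiation costs at most a power of $\bar\phi$, $\ell_x^{-1}$ and $1+s^{-1}$. By (9), $|H_s(h)|\le Cs^{-d/2}e^{-c\ell_x^2/s}$ on $\Sigma$. Half of this exponential turns powers of $s^{-1}$ into powers of $\ell_x^{-1}$. Using (7), we get for $m\ge0$
$$|\partial_s^m(\partial_s+\Delta)\Psi(s,\zeta)|\le C_m\bar\phi^{\,C_m}e^{-c\ell_x^2/s}\sup_{w\in\Sigma}|e^{-\phi(\zeta+h)}| .\tag{10}$$

**Step 3: size and initial value.** Let $|\zeta-x|\le\delta\ell_x$. With $\nu=\nabla\psi(\zeta)$ and $L=\delta\ell(\tau(\zeta))$, write
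$$\Psi(s,\zeta)=F(s,\zeta;0,L)+\int_0^1\nu\cdot\partial_\nu F(s,\zeta;\lambda\nu,L)\,d\lambda .$$
Here $f$ is evaluated within distance $4\delta\ell_x$ of $x$, where $|f|\le Ce^{-\phi(x)/2}$ by (8).

The first term is a Gaussian integral with $\operatorname{Re}L^2\ge|L|^2/2$. It is bounded by $Ce^{-\phi(x)/2}$, and for $\zeta=x$ it tends to $f(x)$ as $s\to0$. The last inequality of (9) persists with $\lambda\nu$ in place of $\nu$. So the second term is at most
$$C(\ell_x^2/s)^{d/2}e^{-c\ell_x^2/s}e^{-\phi(x)/2}.$$
Hence $|\Psi(s,\zeta)|\le Ce^{-\phi(x)/2}$ and $\Psi(0+,x)=f(x)$.

By Cauchy's inequalities and (10), every derivative of $\Psi$ on $(0,\infty)\times D$ is $O(\bar\phi^{\,C}e^{-\phi/2})$, with $C$ depending on its order. So $\Psi$ extends smoothly to $s=0$, and smoothly by zero outside $D$. Put
$$\Phi^\theta=e^{-\gamma s}\Psi,\qquad r^\theta=e^{-\gamma s}e^{\phi}(\partial_s+\Delta)\Psi\ \text{ in }D,\qquad r^\theta=0\ \text{ outside }D.$$
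Properties 1, 3 and 4 now follow from (7).

**Step 4: the control is small in the complex domain.** We claim that
$$|\partial_s^mr^\theta(s,\zeta)|\le C_me^{-s-c\bar\phi(x)}\qquad\text{for }|\zeta-x|\le\alpha\ell_x .\tag{11}$$

Suppose first that $\psi(x)\ge\eta$. By (8) and (9), $|\arg\phi(\zeta)|\le\alpha+O(\delta)$, $|\phi(\zeta)|\ge\phi(x)/3$, and
$$\phi(\zeta+h)-\phi(\zeta)=\delta\,\phi(\zeta)\big(1+i\nu_x\cdot w+O(\delta)\big).$$
The argument of this difference has absolute value at most
$$\alpha+\arctan(1+2\eta)+O(\delta)\le\frac\pi2-\eta .$$
Its real part is therefore at least $c\phi(x)=c\bar\phi$, and (10) gives (11). This is the step that requires $\alpha<\pi/4$.

Suppose next that $\psi(x)<\eta$. Then $\bar\phi=M$ and $|\phi(\zeta+h)-\phi(\zeta)|\le CM$. On the other hand, by (7),
$$c\ell_x^2/s+\gamma s/2\ge c'\ell_x\sqrt\gamma\ge c'M\log M .$$
Again (10) gives (11). Smoothness and rapid decrease of $r^\theta$ follow from (11) by Cauchy's inequalities.

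**Step 5: Fourier decay.** Let $\xi\neq0$. On each line in $D$ parallel to $\xi$, move the contour from $x$ to $x-i\alpha\ell_x\xi/|\xi|$. The ends contribute nothing, by (11). The Jacobian is bounded, since $\nabla\ell_x=O(\delta)$ by (6) and (8). Thus
$$|\hat r^\theta|+|\partial_s\hat r^\theta|\le Ce^{-s}\int_De^{-c\bar\phi-\alpha\ell_x|\xi|}\,dx .$$
By (6), considering $|\xi|\le\bar\phi$ and $|\xi|>\bar\phi$ separately,
$$\alpha\ell_x|\xi|\ge\frac{\omega(\bar\phi)}{\bar\phi}|\xi|+\frac{|\xi|}{\log^2\bar\phi}\ge\omega(|\xi|)-\omega(\bar\phi)+\frac{|\xi|}{\log^2\bar\phi}.$$
Moreover $\omega(\bar\phi)=o(\bar\phi)$ and $e^{-|\xi|/\log^2\bar\phi}\le C(\log\bar\phi)^{2d}(1+|\xi|)^{-d}$. Since $\bar\phi\ge Me^{|x|-\eta}$, property 2 follows for large $M$. ∎

## 3. Failure of unique continuation: Theorem 1(b)

We may assume that $\mathcal O$ is centred at $0$ and has radius less than $\pi$. Choose $\eta$ small and then $M$ large, so that $R(M,\infty)$ is less than this radius. With $\theta=0$, put $\Psi=e^{\gamma s}\Phi^\theta$ and $r=e^{\gamma s}r^\theta$. These real functions are supported in a fixed compact subset of $\mathcal O$, and
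$$(\partial_s+\Delta)\Psi=r\Phi_0,\qquad\Psi(0)=\Phi_0 .$$
Regard them as functions on $\mathbb T^d$. By property 2, the map $s\mapsto r(s)\in H_\omega$ is locally Lipschitz.

Consider the stochastic Volterra equation in $H_\omega$
$$Y(t)=r(t)+\int_0^tr(t-s)\,\sigma(s)\,dW(s),\qquad \sigma=\varepsilon^{-1}(1+\|Y\|_\omega).$$
By the Itô isometry, its right side is a contraction on progressively measurable processes for the norm $(\mathbb E\int_0^Te^{-\lambda t}\|Y\|_\omega^2dt)^{1/2}$, if $\lambda$ is large. So it has a unique solution on $[0,\infty)$. Define
$$b=-Y/\sigma,\qquad Z=\sigma\Phi_0,\qquad z(t)=\Psi(t)+\int_0^t\Psi(t-s)\,\sigma(s)\,dW(s).$$
Then $\|b\|_\omega\le\varepsilon$, $z(0)=\Phi_0\neq0$, and the supports are as claimed. By the stochastic Fubini theorem,
$$\begin{aligned}dz&=\Big(\partial_s\Psi(t)+\int_0^t(\partial_s\Psi)(t-s)\,\sigma(s)\,dW(s)\Big)dt+\sigma\Phi_0\,dW\\&=(-\Delta z+Y\Phi_0)\,dt+Z\,dW .\end{aligned}$$
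Since $Y\Phi_0=-bZ$, this is (2).

If $G_0\cap\mathcal O=\emptyset$, then (3) reads $\mathbb E\langle y(T),z(T)\rangle=\langle y_0,\Phi_0\rangle$. The Cauchy–Schwarz inequality finishes the proof. ∎

## 4. Proofs of Theorems 3 and 2(b)

Let $\rho=\rho(G_0)>\rho_\omega$. After a translation, the lift of $G_0$ to $\mathbb R^d$ does not meet $\{|x|<\rho\}$. Translation does not change the law of the noise (4).

By (5), there is $\eta\in(0,1/100]$ such that $R(M,M^{2+\eta})<\rho$ for arbitrarily large $M$. Call these $M$ *admissible*. Let $\mathcal K=L^2([0,1]^d;H^1(0,\infty))$. For periodic $f$, define
$$(\mathcal Tf)(\theta,s)=\int_{\mathbb R^d}f(x)\,\Phi^\theta(s,x)\,dx .$$
The operator $\mathcal T$ is bounded from $H^{-2}(\mathbb T^d)$ to $\mathcal K$.

**Lemma 5.** *There are $c,C_*>0$ such that, for all large admissible $M$ and all $f\in L^2(\mathbb T^d)$,*
$$2\operatorname{Re}\langle\mathcal T\Delta f,\mathcal Tf\rangle\ge-(2\gamma+1)\|\mathcal Tf\|^2-\frac{C_*}{M^2}\sum_ke^{-2\omega(|k|)}\|\mathcal T(e_kf)\|^2,\tag{12}$$
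$$\|\mathcal T(\mathbf 1_{G_0}f)\|^2\le\delta_M\|f\|^2,\qquad\|\mathcal T1\|^2\ge ce^{-2M},\qquad\text{where }\delta_M=C_*e^{-M^{2+\eta}/2}.\tag{13}$$

*Proof.* By property 1,
$$\mathcal T\Delta f=-\partial_s\mathcal Tf-\gamma\mathcal Tf+\mathcal Rf,\qquad (\mathcal Rf)(\theta,s)=\int f\Phi_0\,r^\theta(s)\,dx.$$
For $g\in H^2(0,\infty)$ we have $-2\operatorname{Re}\langle g',g\rangle_{H^1}=|g(0)|^2+|g'(0)|^2\ge0$. So the left side of (12) is at least $-(2\gamma+1)\|\mathcal Tf\|^2-\|\mathcal Rf\|^2$. Plancherel's theorem, property 2 and the Cauchy–Schwarz inequality give
$$\|\mathcal Rf\|^2\le CM^{-2}\int e^{-2\omega(|\xi|)}|\widehat{f\Phi_0}(\xi)|^2d\xi .$$

Now use the trace inequality $|g(0)|\le\|g\|_{H^1(0,\infty)}$, and the identity
$$\Big|\int he_k\Big|^2+\Big|\int he_{-k}\Big|^2=|\hat h(k)|^2+|\hat h(-k)|^2$$
with $h=e^{i\theta\cdot x}f\Phi_0$. They give
$$\sum_ke^{-2\omega(|k|)}\|\mathcal T(e_kf)\|^2\ge\sum_ke^{-2\omega(|k|)}\int_{[0,1]^d}|\widehat{f\Phi_0}(k-\theta)|^2d\theta .$$
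By subadditivity, the right side is at least $e^{-2\omega(\sqrt d)}\int e^{-2\omega(|\xi|)}|\widehat{f\Phi_0}|^2d\xi$. This proves (12).

The first part of (13) follows from property 3 with $N=M^{2+\eta}$. For $|\theta|\le1/\rho$ we have $\cos(\theta\cdot x)\ge1/2$ on $|x|\le\rho$. Hence property 3 also gives
$$\operatorname{Re}(\mathcal T1)(\theta,0)\ge ce^{-M}-Ce^{-M^{2+\eta}/4}.$$
The trace inequality gives the second part. ∎

Let $y$ solve (1) with $a=0$, $B=0$ and $y_0=1$. Put $\Gamma=2\gamma+2$ and
$$\mathcal N=(1+T)\sup_{t\le T}\mathbb E\|y(t)\|^2+\mathbb E\int_0^T(\|u\|^2+\|v\|^2)\,dt<\infty .$$
Apply Itô's formula to $e^{\Gamma t}\|\mathcal Ty\|^2$. Use Lemma 5, and use $\|g+h\|^2\ge\frac12\|g\|^2-\|h\|^2$ in the Itô correction. This gives
$$e^{\Gamma T}\mathbb E\|\mathcal Ty(T)\|^2\ge ce^{-2M}-e^{\Gamma T}\delta_M\mathcal N+\int_0^Te^{\Gamma t}S(t)\,dt,\tag{14}$$
where
$$S=\frac12\sum_j\mathbb E\|\mathcal T(b_jy)\|^2-\frac{C_*}{M^2}\sum_ke^{-2\omega(|k|)}\,\mathbb E\|\mathcal T(e_ky)\|^2 .$$
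Since $\gamma=o(M^{2+\eta})$, for each fixed $T$ we have
$$e^{\Gamma T}\delta_M=o(e^{-2M})\qquad(M\to\infty).\tag{15}$$

**Proof of Theorem 3.** Under the hypothesis on $q$, we have $S\ge0$ for large $M$. By (14) and (15), $y(T)$ is not almost surely zero, whatever the controls.

If $\omega$ is not quasi-analytic, then $\rho_\omega=0$, and we can fix one large $M$ with $R(M,\infty)<\rho$. Then $\mathcal T\mathbf 1_{G_0}=0$, so (14) holds with $\delta_M=0$. It bounds $\mathbb E\|y(T)\|^2$ from below by a positive number independent of the controls. ∎

**Proof of Theorem 2(b).** We imitate homogeneous noise by fast oscillations in time.

For $n\ge1$ let $\sigma_n=\varepsilon2^{-n-1}$. Choose admissible $M_n\to\infty$ with $C_*M_n^{-2}\le\sigma_n^2/2$, and write $\mathcal T_n,\Gamma_n,\delta_n$ for the corresponding objects. Choose $K_n$ so that
$$\sigma_n^2\sum_{|k|>K_n}e^{-2\omega(|k|)}\|\mathcal T_n(e_kf)\|^2\le\delta_n\|f\|^2\qquad\text{for all }f\in L^2 .$$
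List the functions $\sigma_ne^{-\omega(|k|)}e_k$, for $n\ge1$ and $|k|\le K_n$, as $\beta_1,\beta_2,\dots$. Let $J_n$ be the finite set of indices coming from $n$. Note that $\sum_j\|\beta_j\|_{C^2}<\infty$. Put
$$b(t,x)=\sum_jc_j(t)\beta_j(x),\qquad c_j(t)=\sqrt2\cos(m_jt),$$
where $m_{j+1}\ge2m_j$, and $m_j\ge\Lambda_n$ for $j\in J_n$. The numbers $\Lambda_n$ are chosen below. For any such choice, $b$ is continuous and $|\hat b(t,k)|\le\varepsilon e^{-\omega(|k|)}$.

Fix $n$ and let $g_{ij}(t)=\operatorname{Re}\mathbb E\langle\mathcal T_n(\beta_iy),\mathcal T_n(\beta_jy)\rangle$. Then $\mathbb E\|\mathcal T_n(by)\|^2=\sum_{i,j}c_ic_jg_{ij}$. The part of this sum with $i,j\notin J_n$ is nonnegative. Hence, for $M=M_n$,
$$S\ge-\delta_n\mathbb E\|y\|^2+\frac12\sum_{i\in J_n\text{ or }j\in J_n}(c_ic_j-\mathbf 1_{i=j})\,g_{ij}.$$
Each function $c_ic_j-\mathbf 1_{i=j}$ in this sum has a primitive bounded by $3/\Lambda_n$. Since $\mathcal T_n$ is bounded on $H^{-2}$, Itô's formula gives
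$$\sup_{[0,T]}|g_{ij}|+\int_0^T|g_{ij}'|\,dt\le C_n\|\beta_i\|_{C^2}\|\beta_j\|_{C^2}\,\mathcal N .$$
Here $C_n$ depends only on $\mathcal T_n$ and $\sum_j\|\beta_j\|_\infty$.

After an integration by parts in $t$, the oscillating sum contributes to (14) at most $C_n'\Lambda_n^{-1}e^{\Gamma_nT}\mathcal N$ in absolute value. The constant $C_n'$ is independent of $T$, the controls and the frequencies $m_j$. Take $\Lambda_n=C_n'/\delta_n$. Then for every $n$,
$$e^{\Gamma_nT}\mathbb E\|\mathcal T_ny(T)\|^2\ge ce^{-2M_n}-3e^{\Gamma_nT}\delta_n\mathcal N .$$
For any $T$ and any controls, the right side is positive for large $n$, by (15). ∎

## 5. An energy estimate and Theorem 1(a)

Put $\tilde a=a-\nabla\cdot B$. The drift in (2) is then $-(\Delta z+\tilde az-B\cdot\nabla z+b\cdot Z)$.

Multiplying $\omega$ by a constant slightly less than $1$ preserves the hypotheses of Theorems 1(a) and 2(a). Since $\omega(\xi)/\log\xi\to\infty$, we may therefore assume from now on that
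$$\sum_ke^{\omega(|k|)}|\hat c(t,k)|\le C\qquad\text{for }c=\tilde a,\ B,\ b.\tag{16}$$
By Young's convolution inequality, $\|cf\|_{\omega'}\le C\|f\|_{\omega'}$ for every nondecreasing subadditive $\omega'$ with $0\le\omega'\le\omega$.

For the bounded function $\omega'=\min(\omega,n)$, Itô's formula produces the positive terms $2\|\nabla z\|_{\omega'}^2+\|Z\|_{\omega'}^2$. Absorbing the lower-order terms, we get
$$\frac d{dt}\mathbb E\|z\|_{\omega'}^2\ge\mathbb E\Big(\|\nabla z\|_{\omega'}^2+\frac12\|Z\|_{\omega'}^2-C_0\|z\|_{\omega'}^2\Big),\tag{17}$$
with $C_0$ independent of $n$. If $\mathbb E\|z(T)\|_\omega^2<\infty$, Gronwall's lemma and monotone convergence show that
$$\sup_t\mathbb E\|z(t)\|^2_\omega+\mathbb E\int_0^T(\|\nabla z\|_\omega^2+\|Z\|_\omega^2)\,dt<\infty,$$
and that (17) holds in integrated form with $\omega'=\omega$.

**Proof of Theorem 1(a).** Let $z(T)\in L^2(\Omega;L^2)$. Repeat the computation with $\omega'=(1-t/T)\min(\omega,n)$. Since $2\omega(|k|)/T\le|k|^2+C_T$, the new term is at least $-\mathbb E(\|\nabla z\|_{\omega'}^2+C_T\|z\|_{\omega'}^2)$. Hence
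$$\mathbb E\|z(t)\|^2_{(1-t/T)\omega}\le C_T'\,\mathbb E\|z(T)\|^2 .$$
So for each $t<T$, almost surely, $|\hat z(t,k)|\le Ce^{-c\omega(|k|)}$ with a random constant $C$.

Levinson's theorem [7, Ch. VII] states the following. Let $\mu$ be a finite complex measure on $\mathbb R$ with
$$\int_0^\infty\frac{\log|\mu|([\xi,\infty))}{1+\xi^2}\,d\xi=-\infty.$$
If the Fourier transform of $\mu$ vanishes on an interval, then $\mu=0$.

The restriction of $z(t,\cdot)$ to a line, parametrized by arclength, is the Fourier transform of a measure with $|\mu|([\xi,\infty))\le Ce^{-c\omega(\xi)/2}$. As $\omega$ is quasi-analytic, the theorem applies.

Suppose $z=0$ on $(0,T)\times G_0$. Using all lines through one point of $G_0$, we get $z(t)=0$ for $t<T$, and hence $z(T)=0$. By (3) and the Hahn–Banach theorem, the reachable set is dense. ∎

## 6. Propagation of smallness in a complex tube

Write $\zeta=x+ip\in\mathbb C^d$ and $\square=(1+\eta)\Delta_x-\Delta_p$.

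**Lemma 6.** *Let $0<\eta\le1/100$ and $R_0>0$. There are $\beta_0,C_1>0$, depending only on $\eta,R_0,d$, with the following property.*

*Let $0<\beta\le\beta_0$, $R\ge R_0$, $\Gamma\ge1$ and $C_1\sqrt\Gamma\le A'\le A$. Let $V>0$ be smooth on $\mathbb C^d$, with $\log V$ plurisubharmonic. Suppose that*
$$V\le1\ \text{ and }\ \square V+\Gamma V\ge0\quad\text{for }|p|\le\beta,\qquad V(x)\le e^{-A}\quad\text{for real }|x|\le R .$$
*Then $V(x)\le e^{-A'}$ for all real $x$ with*
$$|x|\le R+(1-5\eta)\frac{4\beta}\pi\log\frac A{A'}-C_1\beta .$$

*Proof.* Let $U=\log V$. Plurisubharmonicity gives $-\Delta_pU\le\Delta_xU$. Hence
$$(2+\eta)\Delta_xU+(1+\eta)|\nabla_xU|^2-|\nabla_pU|^2+\Gamma\ge0\qquad\text{for }|p|\le\beta.\tag{18}$$
Put $\beta'=(1-\eta)\beta$, $\alpha=\pi/4+3\eta<1$, $\mu=\alpha/\beta'$ and $R_1=R-\beta$. Then
$$(1-5\eta)\frac{4\beta}{\pi}\le\frac1\mu\le2\beta,$$
and $R_1\ge R_0/2$ if $\beta_0$ is small.

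For $|x|\le R_1$ and a real unit vector $e$, the function $\lambda\mapsto U(x+\lambda\beta e)$ is subharmonic and nonpositive in the upper half of the unit disc. It is at most $-A$ on the diameter. The two-constants theorem gives $c_0=c_0(\eta)\in(0,1)$ such that
$$U\le-c_0A\qquad\text{for }|x|\le R_1,\ |p|\le\beta'.$$

If $c_0A\le A'$, the radius in the conclusion is at most $R$ for large $C_1$, and there is nothing to prove. Otherwise let
$$\Lambda(x)=c_0Ae^{-\mu(|x|-R_1)},$$
and let $R_2>R_1$ be the radius at which $\Lambda=A'$. Write $\nu=x/|x|$, $P=\mu p$ and $P^\perp=P-(\nu\cdot P)\nu$. Define the barrier
$$w=A'-\Lambda g,\qquad g=\cos\big((1-\eta)\,\nu\cdot P\big)-\eta^{-1}|P^\perp|^2 .$$

We claim that $U\le w$ on $\{R_1\le|x|\le R_2,\ |P|\le\alpha\}$. Since $g\le1$, this holds for $|x|=R_1$ and for $|x|=R_2$. If the claim fails, $U-w$ attains its maximum at a point $\zeta$ with $R_1<|x|<R_2$. There are two cases.

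*Case 1: $|P|<\alpha$ and $|P^\perp|\le\eta$.* The maximum is interior. Along the complex line $\zeta+\lambda\nu$, near $\lambda=0$, both $\nu$ and $P^\perp$ are constant. At $\lambda=0$,
$$\Delta_\lambda w=-\mu^2\Lambda\Big[(2\eta-\eta^2)\cos\big((1-\eta)\nu\cdot P\big)-\eta^{-1}|P^\perp|^2\Big]<0,$$
because $(2-\eta)\cos1>1$. Since $\Delta_\lambda U\ge0$, this contradicts maximality.

*Case 2: $|P|=\alpha$ or $|P^\perp|>\eta$.* We first show that
$$|\nabla_Pg|\ge\max\{(1+\eta)|g|,\ 1/2\}.\tag{19}$$
If $|P^\perp|>\eta$, then
$$|\nabla_Pg|\ge2\eta^{-1}|P^\perp|\ge2\max(1,\eta^{-1}|P^\perp|^2)\ge2|g|,$$
and (19) follows. Otherwise $|P|=\alpha$ and $|\nu\cdot P|\ge\alpha-\eta$. So $\vartheta=(1-\eta)|\nu\cdot P|$ lies in $[\pi/4+\eta,1]$. Then $0<g\le\cos\vartheta$ and $|\nabla_Pg|\ge(1-\eta)\sin\vartheta$, and (19) follows from $\tan\vartheta\ge(1+\eta)/(1-\eta)$.

At the maximum point,
$$\nabla_xU=\nabla_xw,\qquad \Delta_xU\le\Delta_xw,\qquad \nabla_pU=\nabla_pw+\lambda p\quad\text{for some }\lambda\ge0.$$
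Since $p\cdot\nabla_pw=-\Lambda P\cdot\nabla_Pg\ge0$, we get $|\nabla_pU|\ge\mu\Lambda|\nabla_Pg|$. Also $|\nabla_xw|\le\Lambda(\mu|g|+C)$ and $|\Delta_xw|\le C\mu^2\Lambda$. Inserting these bounds and (19) into (18) gives
$$0\le C\mu^2\Lambda-\Lambda^2\big(\eta\mu^2/8-C\mu\big)+\Gamma .$$
As $\Lambda\ge C_1\sqrt\Gamma$, this is false when $\beta_0$ is small and $C_1$ is large. The claim follows.

At $p=0$ the claim gives $U\le A'-\Lambda$. This is at most $-A'$ for $R_1\le|x|\le R_1+\mu^{-1}\log(c_0A/2A')$. Taking $C_1\ge1+2\log(2/c_0)$ finishes the proof. ∎

## 7. Proof of Theorem 2(a)

Fix $\rho'$ and $\eta\in(0,1/100]$ with $\rho(G_0)<\rho'<(1-18\eta)\rho_\omega$. By compactness, finitely many balls of radius $\rho'$ with centres $x_i\in G_0$ cover $\mathbb T^d$. Choose $R_0>0$ so that the closed balls of radius $R_0$ about the $x_i$ lie in $G_0$.

Since $\rho_\omega>0$ and $\mathcal I(M,M^2)\le\frac4\pi\frac{\omega(M)}M\log M$, we have
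$$\omega(\xi)\ge c\,\xi/\log\xi\qquad\text{for large }\xi.\tag{20}$$

Let $(z,Z)$ solve (2) with $\mathbb E\|z(T)\|_\omega^2<\infty$. For $0\le t'<t''\le T$ and a parameter $\gamma\ge1$, put
$$I[F]=\mathbb E\int_{t'}^{t''}e^{-\gamma(t-t')}F(t)\,dt,\qquad V_\infty(x)=I\big[|z(\cdot,x)|^2\big],$$
$$\mathcal D=e^{-\gamma(t''-t')}\,\mathbb E\|z(t'')\|_\omega^2,\qquad \mathcal E=I\big[\|z\|_\omega^2+\|\nabla z\|_\omega^2+\|Z\|_\omega^2\big]+\mathcal D .$$
All constants below are independent of $z,t',t'',\gamma$.

For $\gamma\ge C_0+1$, (17) gives
$$\mathbb E\|z(t')\|_\omega^2+I\big[\|z\|_\omega^2+\|\nabla z\|_\omega^2+\tfrac12\|Z\|_\omega^2\big]\le2\gamma I\big[\|z\|_\omega^2\big]+\mathcal D .$$
Splitting the frequencies at $|k|=2\sqrt\gamma$ gives
$$2\gamma\|z\|_\omega^2\le\tfrac12\|\nabla z\|_\omega^2+2\gamma e^{2\omega(2\sqrt\gamma)}\|z\|_{L^2}^2.$$
Hence, for large $\gamma$,
$$\mathbb E\|z(t')\|_\omega^2\le2\gamma\mathcal E,\qquad \mathcal E\le e^{\sqrt\gamma}\int_{\mathbb T^d}V_\infty+3\mathcal D.\tag{21}$$

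**Proposition 7.** *For all sufficiently large $\gamma$,*
$$\mathcal E\le e^{\gamma^{1-\eta}}\Big(\int_{G_0}V_\infty+\mathcal D\Big).$$

*Proof.* Put $N_0=\gamma^{1-\eta}$. If the inequality fails, we may normalize $z$ so that
$$\mathcal E=1,\qquad\int_{G_0}V_\infty+\mathcal D\le e^{-N_0}.\tag{22}$$
We show that $V_\infty$ is then so small on all of $\mathbb T^d$ that (21) is violated.

**Step 1: truncation.** Let $N\le N_0$ satisfy $\omega(N)\ge\gamma^{1/2+\eta}$. Put
$$\beta=(1-2\eta)\,\omega(N)/N,\qquad A=\eta\,\omega(N).$$
For large $\gamma$ we have $\beta\le\beta_0$ and $A\le N_0$.

Write $f_N$ for the part of $f$ with frequencies $|k|\le N$, viewed as an entire function. We have $\sum_ke^{(1-\eta)\omega(|k|)}|\hat f(k)|\le C\|f\|_\omega$, and $\beta|k|\le(1-2\eta)\omega(|k|)$ for $|k|\le N$. Therefore
$$|f_N|\le C\|f\|_\omega\ \text{ for }|p|\le\beta,\qquad |f-f_N|\le Ce^{-A}\|f\|_\omega\ \text{ for }p=0.\tag{23}$$

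A pair of frequencies $(k,l)$ contributes to $(cf)_N-c_Nf_N$ only if
$$|k+l|\le N<\max(|k|,|l|)\qquad\text{or}\qquad\max(|k|,|l|)\le N<k+l\text{ in norm}.$$
In both cases,
$$\beta|k+l|\le(1-\eta)\big(\omega(|k|)+\omega(|l|)\big)-A .$$
In the first case this follows from monotonicity of $\omega$. In the second it follows from $\omega(|k|)+\omega(|l|)\ge|k+l|\,\omega(N)/N$ and $|k+l|>N$.

By (16), it follows that for each $\zeta$ with $|p|\le\beta$,
$$dz_N=-(\Delta z_N+\tilde a_Nz_N-B_N\cdot\nabla z_N+b_N\cdot Z_N+F_N)\,dt+Z_N\cdot dW,$$
where the coefficients are bounded uniformly in $N$, and $I[|F_N(\zeta)|^2]\le Ce^{-2A}$.

For holomorphic $f$,
$$2\operatorname{Re}(\bar f\Delta f)=\tfrac12(\Delta_x-\Delta_p)|f|^2,\qquad|\nabla f|^2=\tfrac14(\Delta_x+\Delta_p)|f|^2 .$$
Apply Itô's formula to $|z_N(t,\zeta)|^2$. The correction $|Z_N|^2$ absorbs the term containing $b_N\cdot Z_N$, up to $C|z_N|^2$. Bound the convection term by $\frac{2\eta}{2+\eta}|\nabla z_N|^2+C|z_N|^2$. This gives
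$$\frac d{dt}\mathbb E|z_N|^2\ge-\frac1{2+\eta}\,\square\,\mathbb E|z_N|^2-C\,\mathbb E|z_N|^2-\mathbb E|F_N|^2 .$$
Let $V_N(\zeta)=I[|z_N(\zeta)|^2]$. Multiply by $e^{-\gamma(t-t')}$ and integrate. By (22) and (23),
$$\square V_N+C\gamma V_N\ge-C(\mathcal D+e^{-2A})\ge-Ce^{-A}\qquad\text{for }|p|\le\beta .$$

Put $V=(V_N+e^{-A})/C_2$, with $C_2$ a large constant. It is the squared norm of a nonvanishing holomorphic map into a Hilbert space, so $\log V$ is plurisubharmonic. For $|p|\le\beta$ it satisfies $V\le1$ and $\square V+C_3\gamma V\ge0$. At real points, (23) gives
$$V\le\max(V_\infty,e^{-A}),\qquad V_\infty\le CV.\tag{24}$$

**Step 2: one propagation step.** Fix $Q>2$ so large that
$$(1-5\eta)(1-2\eta)\tfrac4\pi\log(Q/2)-C_1\ge(1-8\eta)\tfrac4\pi\log Q .$$
Suppose that $V_\infty\le e^{-\eta\omega(N)}$ on the ball of radius $R\ge R_0$ about $x_i$ in $\mathbb R^d$. Apply Lemma 6 with $\Gamma=C_3\gamma$ and $A'=2A/Q$. This is allowed for large $\gamma$, since $A\ge\eta\gamma^{1/2+\eta}$. By (24), we obtain
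$$V_\infty\le Ce^{-2A/Q}\le e^{-\eta\omega(N)/Q}\qquad\text{for }|x-x_i|\le R+(1-8\eta)\frac4\pi\,\frac{\omega(N)}N\log Q .$$

**Step 3: iteration.** Since $\mathcal E=1$, the function $V_\infty$ is bounded and Lipschitz with uniform constants. By (22), on the ball of radius $R_0$ about $x_i$,
$$V_\infty\le Ce^{-N_0/(d+1)}\le e^{-\eta\omega(N_0)}.$$

Define $N_j$ by $\omega(N_j)=Q^{-j}\omega(N_0)$. Let $J$ be the last index with $\omega(N_J)\ge\gamma^{1/2+\eta}$, and put $M=\gamma^{1/2+2\eta}$. By (20), for large $\gamma$ we have $J\ge2$ and $N_{J-1}\le M$. Also $N_0\ge M^{2-10\eta}$.

Apply Step 2 with $N=N_0,\dots,N_{J-1}$. Since $\omega(\xi)/\xi$ is nonincreasing,
$$\sum_{j=1}^{J-1}\frac{\omega(N_j)}{N_j}\log Q\ \ge\ \sum_{j=1}^{J-1}\int_{N_j}^{N_{j-1}}\frac{\omega(\xi)}{\xi}\,d\log\omega(\xi)\ \ge\ \int_M^{N_0}\frac{d\omega(\xi)}\xi\ \ge\ \int_M^{N_0}\frac{\omega(\xi)}{\xi^2}d\xi-\frac{\omega(M)}M .$$
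By (5), the final radius is at least $(1-18\eta)\,\mathcal I(M,M^2)-o(1)$. This exceeds $\rho'$ for all large $\gamma$. Hence
$$V_\infty\le\exp(-\eta\gamma^{1/2+\eta})\qquad\text{on all of }\mathbb T^d.$$
Now (21) gives
$$1\le(2\pi)^d\exp\big(\sqrt\gamma-\eta\gamma^{1/2+\eta}\big)+3e^{-N_0},$$
which is false for large $\gamma$. ∎

**End of the proof.** By Proposition 7 and (21), for large $\gamma$,
$$e^{-2\gamma^{1-\eta}}\,\mathbb E\|z(t')\|_\omega^2\le\mathbb E\int_{t'}^{t''}\!\!\int_{G_0}z^2\,dx\,dt+e^{-\gamma(t''-t')}\,\mathbb E\|z(t'')\|_\omega^2 .$$
Define $\gamma_n$ and $t_n$ by
$$\gamma_n^{1-\eta}=2^n\gamma_0^{1-\eta},\qquad t_0=0,\qquad t_{n+1}=t_n+4\gamma_n^{-\eta}.$$
Choose $\gamma_0$ so large that the inequality applies and all $t_n\le T$.

Since $\gamma_n(t_{n+1}-t_n)=2\gamma_{n+1}^{1-\eta}$, the inequalities on the intervals $[t_n,t_{n+1}]$ telescope. The remainder tends to zero because $\mathbb E\|z(t)\|_\omega^2$ is bounded. Thus
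$$\|z(0)\|_{L^2}^2\le C_T\,\mathbb E\int_0^T\!\!\int_{G_0}z^2\,dx\,dt .$$
By density, this holds for every $z(T)\in L^2(\Omega,\mathcal F_T;L^2)$.

The functional $\mathbf 1_{G_0}z\mapsto-\langle y_0,z(0)\rangle$ is therefore well defined and bounded on a subspace of the space of controls. By the Hahn–Banach and Riesz theorems, it is represented by a control $u$. With this $u$ and $v=0$, (3) gives $\mathbb E\langle y(T),z(T)\rangle=0$ for every $z(T)$. Hence $y(T)=0$. ∎
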